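# A tight logarithmic approximation for non-uniform buy-at-bulk network design

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $O(\log k)$-approximation for multicommodity non-uniform buy-at-bulk network design with $k$ demand pairs. Demands are arbitrary, and costs may lie on both vertices and edges. The previous bounds were $O(\log^4 k)$ in general and $O(\log^3 n)$ for polynomially bounded demands. Our ratio is optimal up to a constant factor unless P = NP. The algorithm applies a penalized-distance cutoff to paths, then sparsifies the resulting structure.

## 1. Introduction

In **non-uniform buy-at-bulk**, we are given an undirected graph on $n$ vertices. Every vertex and edge has a fixed cost $c\ge0$ and an unrelated length $\ell\ge0$. There are $k\ge2$ pairs $(s_i,t_i)$ with demands $d_i>0$. We must choose $s_i$–$t_i$ paths $P_i$ minimizing
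$$c\Big(\bigcup_i P_i\Big)+\sum_i d_i\,\ell(P_i).$$
This is the standard two-metric form of network design with economies of scale [CHKS]. We assume that the instance is feasible. Logarithms are base two.

### Previous results

| Setting | Ratio | Source |
|---|---|---|
| Edge costs, unit demands | $\exp(O(\sqrt{\log k\log\log k}))$ | Charikar–Karagiozova [CK] |
| Edge or vertex costs, arbitrary demands | $O(\log^4k)$ | Chekuri–Hajiaghayi–Kortsarz–Salavatipour [CHKS] |
| Edge or vertex costs, polynomial demands | $O(\log^3 n)$ | Kortsarz–Nutov [KN] |
| **Edge and vertex costs, arbitrary demands** | $O(\log k)$ | **This paper** |

Logarithmic ratios were known in special cases, notably a single sink [MMP, CHKS] and uniform edge cost functions [AA, FRT]. Chekuri and Jain [CJ] proved that the natural multicommodity linear program with edge costs has polylogarithmic integrality gap.

With vertex costs, the problem is set-cover hard. With edge costs only, Andrews [And] proved $\Omega(\log^{1/2-\varepsilon}n)$ hardness, unless NP has randomized quasi-polynomial algorithms. Whether the general problem admits a logarithmic approximation has remained open. These are the best results I know; I cite from memory and could not search the literature.

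### New results

**Theorem 1.** Non-uniform buy-at-bulk has a deterministic polynomial-time $O(\log k)$-approximation. Unless P = NP, this is optimal up to a constant factor.

**Theorem 2 (length-constrained Steiner forest).** Suppose bounds $L_1,\dots,L_k$ are given, and some subgraph of cost $C^*$ connects every pair $i$ within length $L_i$. In deterministic polynomial time, we can find a subgraph of cost $O(\log k)C^*$ that connects every pair $i$ within length $O(\log k)L_i$.

This guarantee was known for edge-cost Steiner *trees* with one diameter bound [M+]. For forests, the known guarantees had larger polylogarithmic factors, even with a common bound [HHZ, Fil, CJ].

**Theorem 3.** The natural linear program has integrality gap $\Theta(\log k)$. With edge costs only, its gap is between $\Omega(\log k/\log\log k)$ and $O(\log k)$.

Theorem 1 settles the approximability of the problem with vertex costs. For edge costs only, it improves the upper bound, but a gap to Andrews's hardness remains.

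### Method and credit

In their work on online facility location, Peng and Tang [PT] compare purchases by the penalized distance "distance $+\ \lambda\cdot$cost". The multiplier $\lambda$ increases along the processing order. A facility opens only when the current distance passes the penalized cutoff, and later points are charged through an earlier anchor.

Section 3 uses a similar cutoff on paths. We read the multiplier from a fractional solution instead of a random rank, and we run the cutoff once for each price $2^j$. Each terminal obtains a *ladder* of increasingly expensive connections to shared hubs.

Buying every ladder is too expensive. Sparsifying them with an ordinary spanner loses a factor $\log k$ at each of $\log k$ rungs. Section 4, the main new ingredient, makes these two losses add instead of multiply.

Several other ideas have precedents:

- Penalized metrics appear in [MMP], and a rank-dependent multiplier in [CK].
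- Ordering clients by fractional distance is the filtering idea used in [STA].
- Treating expensive vertices as a covering problem is familiar from [NPS].
- Our ball growing follows [AP], and merging clusters between length scales follows spanner constructions such as [LS].

## 2. The relaxation

Attach a new leaf to each of the $2k$ endpoints, with zero cost and length on both the leaf and its edge. These leaves become the terminals. Subdivide every edge, placing its cost and length on the new vertex. Finally, remove each vertex's length and add half of it to each incident edge.

Costs and lengths of terminal-to-terminal paths are unchanged. We may therefore assume that **costs are on vertices, lengths are on edges, and the terminals are distinct and have cost zero**. A solution is a vertex set $H$, and $\operatorname{dist}_H$ denotes distance in the subgraph it induces.

Call $(x,L)$ *feasible* if, for each $i$, there is a random simple $s_i$–$t_i$ path $P_i$ satisfying
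$$\Pr[v\in P_i]\le x_v\quad\text{for all }v,\qquad \mathbb E\,\ell(P_i)\le L_i. \tag{1}$$
The natural relaxation minimizes $\sum_v c(v)x_v+\sum_i d_iL_i$ over feasible $(x,L)$.

This is a polynomial-size linear program. For each $i$, require a unit flow of total length at most $L_i$ that obeys the vertex capacities $x$. Decomposing the flow into paths and discarding cycles gives (1). Every integral solution gives a feasible point of the same value.

**Theorem 4 (rounding).** Given a feasible $(x,L)$, we can find in deterministic polynomial time a set $H$ with
$$c(H)\le O(\log k)\sum_v c(v)x_v,\qquad \operatorname{dist}_H(s_i,t_i)\le O(\log k)L_i\quad\text{for every }i.$$

Rounding an optimal fractional solution gives the upper bounds in Theorems 1 and 3. Fixing $L$, minimizing $\sum_v c(v)x_v$, and rounding gives Theorem 2. The lower bounds are proved in Section 5.

## 3. From penalized distances to ladders

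### 3.1 Ladder systems

A **ladder system** has a set $U$ of clients and a separate set $Y$ of hubs, with weights $w(y)\ge1$. Each client $u$ has a length $L_u>0$, an integer height $h_u\ge0$, and hubs $p_0(u),\dots,p_{h_u}(u)$. These hubs need not be distinct, but they satisfy
$$w(p_j(u))\ge 2^j. \tag{2}$$
The **rung** $(u,j)$ is an edge between $u$ and $p_j(u)$, of price $2^j$ and length $L_u$. The rungs form a bipartite multigraph. We call $p_{h_u}(u)$ the *top hub* of $u$. The *size* of the system is $M=|U|+w(Y)$.

**Theorem 5 (ladder sparsification).** In deterministic polynomial time, we can select rungs of total price at most $16|U|+201\,w(Y)$ that connect every client $u$ to its top hub within length $208\,L_u\log(4M)$.

We prove this in Section 4. The rest of this section derives Theorem 4 from it.

### 3.2 Penalized balls

If $\sum_v c(v)x_v=0$, the set of all zero-cost vertices satisfies Theorem 4. Otherwise, rescale costs so that
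$$\sum_v c(v)x_v=k. \tag{3}$$
Our target cost is now $O(k\log k)$.

We may assume that every $L_i$ is positive. Indeed, replace a zero by a number so small that the promised distance bound is below every positive edge length. Write $L_u=L_i$ for both terminals $u$ of pair $i$.

Define the penalized distance
$$D_\lambda(u,v)=\min\{\ell(P)+\lambda\,c(P\setminus\{v\}) : P\text{ is a }u\text{–}v\text{ path}\}.$$
It omits the cost of the last vertex and can be computed by a shortest-path algorithm. For a terminal $u$ and an integer $j\ge0$, put
$$\lambda_j(u)=L_u/2^j,\qquad B_j(u)=\{v:D_{\lambda_j(u)}(u,v)\le3L_u\}.$$
The inequality $D_{\lambda_j(u)}(u,v)\le\alpha L_u$ says exactly that some $u$–$v$ path $P$ satisfies
$$\frac{\ell(P)}{L_u}+\frac{c(P\setminus\{v\})}{2^j}\le\alpha. \tag{4}$$

Let $J_i$ be the least $j\ge0$ with $t_i\in B_j(s_i)$. Terminals have cost zero, so this condition is symmetric in $s_i$ and $t_i$. Put $h=\lceil\log k\rceil$. By (1) and (3),
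$$\mathbb E\big[\ell(P_i)/L_i+c(P_i)/2^h\big]\le2,$$
so $J_i\le h$. By (4), pair $i$ has a **direct path** of length at most $3L_i$ and cost at most $3\cdot2^{J_i}$.

A **request** is a pair $(u,j)$ with $u\in\{s_i,t_i\}$ and $0\le j<J_i$. There are at most $2kh$ requests. Split the ball of each request into
$$B_j^-(u)=\{v\in B_j(u):c(v)\le2^j\},\qquad B_j^+(u)=B_j(u)\setminus B_j^-(u).$$

**Lemma 6.** Every request $(u,j)$ satisfies at least one of
$$\text{(a)}\ \sum_{v\in B_j^-(u)}c(v)x_v\ge\frac{2^j}{4},\qquad\qquad \text{(b)}\ \sum_{v\in B_j^+(u)}x_v\ge\frac14.$$

*Proof.* Let $u$ belong to pair $i$. By Markov's inequality, $\ell(P_i)\le2L_u$ with probability at least $1/2$. Any such path costs more than $2^j$, since otherwise (4) would give $J_i\le j$.

Follow this path from $u$, up to and including the first vertex at which the accumulated cost exceeds $2^j$. By (4), every vertex of this prefix lies in $B_j(u)$. The sum of $\min\{c(v),2^j\}$ over the prefix is at least $2^j$. Taking expectations and using (1),
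$$\sum_{v\in B_j(u)}x_v\min\{c(v),2^j\}\ge 2^j/2.$$
This is impossible if both (a) and (b) fail. ∎

Call a request *light* if (a) holds, and *heavy* otherwise.

### 3.3 Opening hubs

**Heavy requests.** By (b), the vector $4x$ fractionally hits the sets $B_j^+(u)$ of all heavy requests. The greedy algorithm hits $m$ sets at cost at most $1+\ln m$ times the fractional optimum [Chv]. It therefore finds a set $Z$ that meets all these sets, lies in their union, and has cost
$$c(Z)\le4k\,(1+\ln(2kh)). \tag{5}$$
Make each $z\in Z$ a hub of weight $2c(z)$. For a heavy request, let $p_j(u)$ be any vertex of $Z\cap B_j^+(u)$.

**Light requests.** For each $j<h$, start with an empty set $A_j$ of anchors. Process the light requests $(u,j)$ in nondecreasing order of $\lambda_j(u)$, which is also the order of $L_u$. Use the following cutoff, with opening price $f_j=7\cdot2^j$:

> Add $u$ to $A_j$ if $D_{\lambda_j(u)}(u,a)>\lambda_j(u)f_j=7L_u$ for every current anchor $a\in A_j$.

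Each $a\in A_j$ gives a hub $(a,j)$, located at $a$, of weight $2^{j+1}$. If $u$ is added, set $p_j(u)=(u,j)$. Otherwise, set $p_j(u)=(a,j)$ for an anchor $a$ within penalized distance $7L_u$.

**Lemma 7.** For every $j$, we have $2^j|A_j|\le4k$.

*Proof.* We show that the sets $B_j^-(a)$, for $a\in A_j$, are disjoint. The bound then follows from (a) and (3).

Suppose $a$ was added before $u$, and $v\in B_j^-(a)\cap B_j^-(u)$. There is a $u$–$v$ path satisfying (4) with $\alpha=3$. There is also an $a$–$v$ path satisfying the same inequality with denominator $L_a$. Since $L_a\le L_u$, it satisfies the inequality with denominator $L_u$ too.

Join the two paths at $v$, which contributes $c(v)/2^j\le1$. This gives $D_{\lambda_j(u)}(u,a)\le7L_u$, so $u$ would not have been added. ∎

By (5) and Lemma 7, the set $Y$ of all hubs has weight
$$w(Y)\le2c(Z)+8kh=O(k\log k). \tag{6}$$
Every request $(u,j)$ now has a hub $p_j(u)$ of weight at least $2^{j+1}$. By (4), $u$ reaches this hub by a path of length at most $7L_u$ whose vertices outside $Z$ cost at most $7\cdot2^j$.

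### 3.4 Proof of Theorem 4

Buy the direct path of every pair with $J_i=0$. These paths cost at most $3k$ in total and meet the distance requirement.

The terminals of the other pairs are the clients of a ladder system. Terminal $s_i$ has height $J_i-1$ and the hubs defined above. Terminal $t_i$ has height $J_i$, with the additional hub
$$p_{J_i}(t_i):=p_{J_i-1}(s_i).$$
This hub has weight at least $2^{J_i}$, so (2) holds. Both terminals of a pair have the same top hub.

Realize the additional rung by the direct path from $t_i$ to $s_i$, followed by the path from $s_i$ to its top hub. This walk has length at most $10L_i$. Its cost outside $Z$ is at most $3\cdot2^{J_i}+7\cdot2^{J_i-1}\le7\cdot2^{J_i}$.

Thus every rung is realized by a walk whose length is at most ten times the rung's length, and whose cost outside $Z$ is at most seven times the rung's price.

Apply Theorem 5. Let $H$ consist of $Z$, the direct paths already bought, and the walks of the selected rungs. By (5) and (6),
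$$c(H)\le3k+c(Z)+7\big(32k+201\,w(Y)\big)=O(k\log k).$$
The system has size $M=O(k\log k)$. Routing each remaining pair through its common top hub gives
$$\operatorname{dist}_H(s_i,t_i)\le2\cdot10\cdot208\,L_i\log(4M)=O(\log k)L_i.$$
Every step is deterministic and takes polynomial time. ∎

## 4. Sparsifying ladders

We first ignore lengths and count rungs. We then handle all length scales with only a constant-factor increase in price.

### 4.1 One scale

**Lemma 8.** In a ladder system of size $M$, we can select in polynomial time rungs of total price at most $16|U|+32\,w(Y)$ that connect every client to each of its hubs using at most $13\log(2M)$ rungs.

*Proof.* For a set $S$ of clients, let $N(S)$ be the set of their hubs.

**Clusters.** While clients remain, choose one, $z$, and put $S_0=\{z\}$. Let $S_{q+1}\supseteq S_q$ be the set of remaining clients that have a hub in $N(S_q)$. Stop at the first $r$ with
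$$w(N(S_{r+1}))\le2\,w(N(S_r)).$$
Remove $S=S_{r+1}$ as a cluster, with center $z$ and *kernel* $N(S_r)$.

The weight starts at one or more and doubles at every earlier step, so $r\le\log M$. After $S$ is removed, no remaining client has a hub in its kernel. The kernels are therefore disjoint, and
$$\sum_S w(N(S))\le2\,w(Y). \tag{7}$$

**Budgets.** Fix a cluster $S$. The *depth* $\delta(u)$ of $u\in S$ is the least $q$ with $u\in S_q$. Thus $\delta(u)\le\log(2M)$.

For $y\in N(S)$, let its *representative* $\rho(y)$ be a client of minimum depth among those in $S$ adjacent to $y$. Every $u\ne z$ has a hub $y_u\in N(S_{\delta(u)-1})$. Define the *parent* of $u$ to be $\pi(u)=\rho(y_u)$. It has smaller depth than $u$.

Define budgets in decreasing order of depth:
$$b(u)=1+\sum_{y:\rho(y)=u}w(y)+\frac12\sum_{v:\pi(v)=u}b(v).$$
Summing over $S$ gives $b(S)\le|S|+w(N(S))+b(S)/2$. Hence
$$b(S)\le2\big(|S|+w(N(S))\big)\le2M. \tag{8}$$

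**Selection.** Select every rung $(u,j)$ with $2^j\le4b(u)$. The selected rungs of $u$ have total price at most $8b(u)$, so (7) and (8) give the price bound.

Every rung between a hub $y$ and its representative is selected, because its price is at most $w(y)\le b(\rho(y))$.

**Routing.** From any client $u\ne z$ of $S$, make the following move along two selected rungs.

1. If all rungs of $u$ are selected, move through $y_u$ to $\pi(u)$. The depth falls by at least one, and the new budget is at least $b(u)/2$.

2. Otherwise, let $(u,j)$ be the highest selected rung of $u$. It exists because $b(u)\ge1$. The next rung is not selected, so $2^j>2b(u)$. Move through $p_j(u)$ to $\rho(p_j(u))$. The depth does not increase, and by (2) the new budget is at least $2^j>2b(u)$.

Either move decreases
$$\varphi(u)=2\delta(u)+\log\frac{2M}{b(u)}$$
by at least one. Since $0\le\varphi\le3\log(2M)$, every client of $S$ reaches $z$ within $6\log(2M)$ rungs.

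To connect $u$ to one of its hubs $y$, go from $u$ to $z$, then to $\rho(y)$, and then to $y$. This uses at most $12\log(2M)+1\le13\log(2M)$ rungs. ∎

### 4.2 All scales: proof of Theorem 5

The *scale* of client $u$ is the integer power $\Lambda$ of $8$ with $L_u\le\Lambda<8L_u$. Process the nonempty scales in increasing order. Let $U_\Lambda$ be the set of clients of scale $\Lambda$.

We maintain a partition of the hubs into *groups*, initially singletons.

> **Invariant.** When scale $\Lambda$ begins, any two hubs in one group are connected within length $\Lambda$ by previously selected rungs.

For a group $K$, put $W(K)=\max_{y\in K}w(y)$. Our potential is $\Phi=\sum_K W(K)$, initially equal to $w(Y)$. Each scale is processed in three steps.

**Step 1: truncate the ladders.** For $u\in U_\Lambda$, let $g_j(u)$ be the group containing $p_j(u)$. Let $m_u$ be the least $j$ with $g_j(u)=g_{h_u}(u)$.

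If $m_u=0$, select $(u,0)$ at price one. By the invariant, this connects $u$ to its top hub within length $2\Lambda$. For every other client of this scale, keep the truncated ladder $g_0(u),\dots,g_{m_u}(u)$.

A *transition* is a pair $(u,j)$ with $j<m_u$ and $g_j(u)\ne g_{j+1}(u)$. It joins these two groups and has *value* $2^j$. By (2), both groups have $W\ge2^j$. The rungs $(u,j)$ and $(u,j+1)$ realize the transition at price $3\cdot2^j$ and length at most $2\Lambda$.

Call a group *active* if it occurs in a truncated ladder. For an active group $K$, let $\tau(K)$ be the largest value of a transition incident to $K$. We claim that this is well defined and that
$$2\tau(g_j(u))\ge2^j\qquad(0\le j\le m_u). \tag{9}$$
If $j<m_u$, the ladder must leave $g_j(u)$ at some index $j'\ge j$, giving a transition of value at least $2^j$. If $j=m_u$, then $(u,m_u-1)$ is a transition of value $2^{j-1}$. This proves the claim.

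Put $T_\Lambda=\sum_{K\text{ active}}\tau(K)$. Since $\tau(K)\le W(K)$, we have $T_\Lambda\le w(Y)$.

**Step 2: connect the clients.** By (9), the truncated ladders form a ladder system whose hubs are the active groups, with weights $2\tau(K)$. Its size is at most $2M$. Apply Lemma 8 and select the corresponding original rungs.

Steps 1 and 2 together have price at most
$$16|U_\Lambda|+64\,T_\Lambda. \tag{10}$$

Each client with a truncated ladder reaches the group of its top hub using at most $13\log(4M)$ rungs, each of length at most $\Lambda$. Moving within a visited group, including the last one, adds at most $\Lambda$ by the invariant. The client $u$ therefore reaches its top hub within length
$$26\Lambda\log(4M)\le208\,L_u\log(4M).$$

**Step 3: merge groups.** Each active group $K$ chooses an incident transition of value $\tau(K)$. Let $\sigma(K)\ne K$ be the group at its other end.

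Consider the graph with edges $\{K,\sigma(K)\}$. Every subgraph has at most as many edges as vertices, and so has a vertex of degree at most two. We can therefore properly 3-color the graph in polynomial time. Choose a color class $R$ with
$$\sum_{K\in R}\tau(K)\ge T_\Lambda/3.$$

For every $K\in R$, select the two rungs of its chosen transition and merge $K$ into $\sigma(K)$. The price is at most $3T_\Lambda$.

Since $\sigma(K)\notin R$ for $K\in R$, the merges form disjoint stars. Two hubs of a new group are connected through at most three old groups and two transitions, and hence within length $7\Lambda$. The next scale is at least $8\Lambda$, so the invariant is preserved.

**Total price.** Consider a star with center $K_0$ and leaves $K_1,\dots,K_q$. Merging it decreases $\Phi$ by
$$\sum_{a=0}^qW(K_a)-\max_{0\le a\le q}W(K_a)\ \ge\ \sum_{a=1}^q\tau(K_a).$$
If the center attains the maximum, the inequality follows from $W(K_a)\ge\tau(K_a)$. If a leaf $K_{a^*}$ attains it, use $W(K_0)\ge\tau(K_{a^*})$ for that leaf instead. This holds because its chosen transition is incident to $K_0$.

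Thus scale $\Lambda$ decreases $\Phi$ by at least $T_\Lambda/3$, and consequently $\sum_\Lambda T_\Lambda\le3w(Y)$. Adding (10) and the merging prices, the total is at most
$$16|U|+67\sum_\Lambda T_\Lambda\le16|U|+201\,w(Y).$$
There are at most $|U|$ nonempty scales, so the algorithm takes polynomial time. ∎

## 5. Lower bounds

### 5.1 Vertex costs

This reduction is standard. Given a set-cover instance with $k$ elements, create a free root, a free vertex for each element, and a unit-cost vertex for each set. Join each set to the root and to its elements. Pair every element with the root, and give everything length zero.

The set vertices of any solution form a cover, and every cover gives a solution of the same cost. Approximating set cover within $(1-\varepsilon)\ln k$ is NP-hard for every fixed $\varepsilon>0$ [DS]. This completes Theorem 1.

For the integrality gap, take as elements the $k=2^q-1$ nonzero vectors of $\mathbb F_2^q$. Take the sets $\{e:\langle e,a\rangle=1\}$ for $a\ne0$. Routing each element through a uniformly random set containing it uses each set with probability at most $2^{1-q}$. The fractional cost is therefore below two. Fewer than $q$ sets leave some nonzero vector uncovered, so the gap is $\Omega(\log k)$.

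### 5.2 Edge costs only

We use random labels on a graph of large girth, in the spirit of [And, DKR].

Fix an integer $r\ge2$. For all $d,g\ge3$, there is a $d$-regular graph of girth at least $g$ with $d^{O(g)}$ vertices [ES]. Take an $8r^2$-regular graph $Q$ of girth greater than $2r$, with $N=r^{O(r)}$ vertices. It has $k=4r^2N$ edges. A path in $Q$ with at most $r$ edges is determined by its endpoints.

Choose an integer $q>N(rN)^4$. Orient the edges of $Q$ and give each edge $e$ an independent uniform shift $\theta_e\in\mathbb Z_q$. Build the following instance.

- For each vertex $u$ of $Q$, create a terminal $u$ and label vertices $(u,a)$, for $a\in\mathbb Z_q$.
- Join $u$ to each $(u,a)$ by a *port*, an edge of cost one and length zero.
- For each oriented edge $e=uv$ and each $a$, join $(u,a)$ to $(v,a+\theta_e)$ by an edge of cost zero and length one.
- For each edge $uv$ of $Q$, create the pair $(u,v)$ with demand $1/(4r^2)$.

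Route pair $e=uv$ along $u,(u,a),(v,a+\theta_e),v$ for a uniform $a$. Capacity $1/q$ on every port suffices, and the total demand is $N$. The fractional optimum is therefore at most $2N$.

**Claim.** For some choice of shifts, every set of at most $rN$ ports connects fewer than $k/2$ pairs within length $r$.

*Proof.* Given a set of bought ports, call a path in $Q$ from $u'$ to $v'$ *matched* if it has at most $r$ edges and its signed sum of shifts equals $b-a$ for some bought ports at $(u',a)$ and $(v',b)$.

Suppose pair $e=uv$ is connected by a simple path of length at most $r$. Its projection to $Q$ must use $e$, by the girth bound. Deleting the terminals splits the path into segments of label vertices, each beginning and ending at a bought port. Each segment projects to a non-backtracking walk with at most $r$ edges, which is a path by the girth bound. Hence $e$ lies on a matched path.

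Suppose at least $k/2=2r^2N$ pairs are connected within length $r$. We can then greedily choose $2rN$ matched paths, each containing an edge absent from all earlier ones.

Describe this configuration by a list of $rN$ ports, allowing repetitions, and two positions in that list for each path. The number of descriptions is at most $(Nq)^{rN}(rN)^{4rN}$.

A fixed description imposes $2rN$ equations on the shifts. Each contains, with coefficient $\pm1$, a shift absent from the earlier equations. They therefore all hold with probability $q^{-2rN}$. The union bound over descriptions is
$$\big(N(rN)^4/q\big)^{rN}<1.\qquad∎$$

For these shifts, every solution either buys more than $rN$ ports or routes at least half the demand over length greater than $r$. It costs at least $rN/2$, so the gap is at least $r/4$. Since $k=r^{O(r)}$, this is $\Omega(\log k/\log\log k)$. This completes Theorem 3. ∎
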